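\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}

\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\O{{\mathcal O}}
\def\J{{\mathcal J}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\cc{{\mathfrak c}}
\def\tV{{\widetilde V}}
\def\tS{{\widetilde S}}
\def\eps{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{On very ampleness for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This paper concerns the very ampleness conjecture of Fujita (see \cite{fujita} and \cite[Section 10.4]{laz}). It predicts that $K_X+(n+2)L$ is very ample for every ample line bundle $L$ on a smooth complex projective variety $X$ of dimension $n$. For varieties with trivial canonical class, the first open case is the following.

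\begin{question}\label{question}
Let $L$ be an ample line bundle on a smooth projective Calabi--Yau threefold. Is $5L$ very ample?
\end{question}

For surfaces, Fujita's conjecture follows from Reider's theorem \cite{reider}. For threefolds, Ein and Lazarsfeld \cite{EL} proved that $K_X+4L$ is base point free, and Fujita \cite{fujita} showed that $K_X+6L$ separates distinct points. In arbitrary dimension, Han \cite{han} recently obtained linear bounds for freeness and for the separation of points, and a proof that $K_X+(n+1)L$ is free has been announced in \cite{openai}. Much less is known about tangent vectors.

On Calabi--Yau threefolds, Oguiso and Peternell \cite{OP} proved that $10L$ is very ample. Gallego and Purnaprajna \cite{GP} improved this to $8L$, and to $6L$ if $L^3>1$. Bayer, Bertram, Macr\`i and Toda \cite{BBMT} showed that a positive answer to Question \ref{question} would follow from a conjectural Bogomolov--Gieseker inequality for tilt-stable complexes. That inequality was later found to fail on some Calabi--Yau threefolds, see \cite{MS}.

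We answer Question \ref{question} unconditionally. The method also proves Fujita's conjecture for a second class of polarized threefolds.

\begin{theorem}\label{thm:main}
Let $L$ be an ample line bundle on a smooth complex projective threefold $X$. Suppose that either
\begin{enumerate}[(a)]
\item $K_X$ is numerically trivial; or
\item $2L-K_X$ is nef and $L^3\geq 10$.
\end{enumerate}
Then every line bundle $N$ for which $N-K_X-5L$ is nef is very ample. In particular, $K_X+mL$ is very ample for all $m\geq5$.
\end{theorem}

The constant $5$ in item (a) is optimal, see Section \ref{sec:example}. Item (b), applied to $L=K_X$, gives the following.

\begin{corollary}
If $X$ is a smooth complex projective threefold with $K_X$ ample and $K_X^3\geq10$, then $mK_X$ is very ample for all $m\geq6$.
\end{corollary}

The proof starts from a subscheme $Z$ of length two which $N$ does not separate. We increase a $\QQ$-divisor until its multiplier ideal first lies in the ideal of $Z$, and arrange that this jump takes place along an integral curve $V$. This step adapts the method of Ein--Lazarsfeld \cite{EL}, Kawamata \cite{kawamata} and Helmke \cite{helmke}. In particular, our invariant $\delta$ is modelled on Helmke's local discrepancy and Ein's deficit \cite{ein}. On surfaces, tangent vectors were treated with $\QQ$-divisors by Ma\c{s}ek \cite{masek}.

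Unlike a minimal log canonical centre, the curve $V$ can be singular, and this is the main difficulty. We show that its multiplicity at $Z$ is large compared to its degree. On the other hand, an inequality in the spirit of Kawamata's subadjunction \cite{subadj} bounds its conductor. If $K_X\equiv0$, only curves of degree one with a non-planar triple point remain, and we exclude those by a separate argument.

\section{Set-up and general results}

\subsection{Notation}\label{subsec:notation}

Throughout, $X$ is a smooth complex projective threefold, $L$ is an ample line bundle, and $N$ is a line bundle such that $N-K_X-5L$ is nef. We make no assumption on $K_X$ before Section \ref{sec:CY}.

By \cite{EL}, $K_X+M$ is base point free if $M$ is ample, $M^3\geq92$, $M^2S\geq7$ for all surfaces $S$, and $M\cdot C\geq3$ for all curves $C$. Hence $N$ is base point free.

We assume that $N$ is not very ample, and fix a subscheme $Z\subset X$ of length two such that $H^0(X,N)\to H^0(Z,N|_Z)$ is not surjective. The image is then spanned by a generator of $N|_Z$. Therefore
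\begin{equation}\label{eq:Z}
\text{a section of $N$ which vanishes at a point of $Z$ vanishes on $Z$.}
\end{equation}
We write $I$ for the ideal sheaf of $Z$, and $\J(D;I^u)$ for the multiplier ideal of an effective divisor $D$ and of $I$ with exponent $u$.

If $Z$ is non-reduced, we denote its support by $x$ and the ideal of $x$ by $\m$. In suitable local coordinates, $I=(z_1,z_2,z_3^2)$. Let $v$ be the monomial valuation with weights $(2,2,1)$. It has log discrepancy $5$, and $I^j=\{v\geq2j\}$. Thus
\begin{equation}\label{eq:v}
v(D)+2u\geq6\quad\Longrightarrow\quad \J(D;I^u)\subset I.
\end{equation}

For an integral curve $V\subset X$, we denote by $\nu:\tV\to V$ the normalization, by $g$ the genus of $\tV$, and by $\cc$ the conductor. We put
$$
\ell=L\cdot V\quad\text{and}\quad \gamma=\operatorname{length}(\O_\tV/\cc).
$$
Sheaves on $\tV$ are identified with their direct images on $V$.

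\subsection{Vanishing theorems and multiplier ideals}

We need the following standard results.
\begin{itemize}
\item \emph{Nadel vanishing} \cite[Theorem 9.4.8]{laz}. If $N-K_X-D$ is ample, then $H^1(X,N\otimes\J(D))=0$.
\item \emph{Local vanishing} \cite[Section 1-2]{KMM}. Let $\pi$ be a projective birational morphism from a smooth variety $Y$, and let $Q$ be a $\pi$-nef $\QQ$-divisor whose fractional part has simple normal crossing (snc) support. Then $R^1\pi_*\O_Y(K_Y+\lceil Q\rceil)=0$.
\item \emph{Koll\'ar vanishing} \cite[Theorem 10.19]{kollar}. Let $f:E\to C$ be a surjection from a smooth projective variety onto a smooth curve. Let $\mathcal M\sim_\QQ K_E+\Delta+f^*Q$ be a line bundle, where $\Delta$ is snc with coefficients in $[0,1)$ and $\deg Q>0$. Then $H^1(C,f_*\mathcal M)=0$.
\item \emph{Skoda's theorem} \cite[Theorem 9.6.21]{laz}. We have $\J(I^3)\subset I$.
\item \emph{The summation formula} (\cite{takagi}, \cite[Corollary 2]{JM}). For nonzero ideals $\mathfrak a,\mathfrak b$, an effective $\QQ$-divisor $D$ and rational $t,u\geq0$,
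$$
\J(D;(\mathfrak a+\mathfrak b)^tI^u)=\sum_{0\leq\beta\leq t}\J(D;\mathfrak a^{t-\beta}\mathfrak b^\beta I^u).
$$
\end{itemize}

\subsection{Bounds on the conductor}

Let $D$ be an effective $\QQ$-divisor, let $\pi:Y\to X$ be a log resolution of $D$ and $I$, and put $B=\pi^*D-K_{Y/X}$. If a component $E$ of $\pi^*D$ has integral coefficient in $B$, we call $(D,E)$ a \emph{jump} with \emph{centre} $V=\pi(E)$. It defines ideal sheaves
$$
J=\J(D)=\pi_*\O_Y(-\fl B)\ \subset\ J'=\pi_*\O_Y(E-\fl B).
$$
By local vanishing,
$$
G:=J'/J=\pi_*\O_E(E-\fl B).
$$
So $G$ is a torsion-free $\O_V$-module. If $V$ is a curve, then $E\to V$ factors through a morphism $f:E\to\tV$, and $G$ is a vector bundle on $\tV$.

\begin{lemma}\label{lem:jump}
Let $(D,E)$ be a jump such that $V$ is a curve and $G\neq0$.
\begin{enumerate}[(a)]
\item If $J'$ is principal at a point of $V$, then $V$ is smooth at that point.
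\item $H^1(\tV,G\otimes\mathcal P)=0$ for every line bundle $\mathcal P$ of degree $>(K_X+D)\cdot V$.
\item If $J'\not\subset I_V$, then $G\cong J'\O_V$ is an ideal of $\O_\tV$ contained in $\cc$, and
$$
2g-2+\gamma\ \leq\ 2g-2-\deg G\ \leq\ (K_X+D)\cdot V.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the stalk of $G$ is cyclic, nonzero and torsion-free. It is therefore isomorphic to the local ring of $V$. Since it is a module over the normalization, that ring is normal.

Item (b) follows from Koll\'ar vanishing, because
\begin{equation}\label{eq:adj}
(E-\fl B)|_E\sim_\QQ K_E+\{B\}|_E-f^*\nu^*(K_X+D).
\end{equation}

In (c), we have $J'=\O_X$ and $J=I_V$ at the generic point of $V$. So $J\subset I_V$, and the resulting map $G\to\O_V$ is generically an isomorphism, hence injective. Its image is stable under multiplication by $\O_\tV$, so it lies in $\cc$. This gives the first inequality. The second follows from (b) with $\mathcal P=\omega_\tV\otimes G^{-1}$.
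\end{proof}

\begin{lemma}\label{lem:subadj}
Suppose that $(X,D)$ is log canonical at the generic point of an integral curve $V$, and that $V$ is a log canonical centre. Then $2g-2+\gamma\leq(K_X+D)\cdot V$.
\end{lemma}

\begin{proof}
By the usual tie-breaking argument \cite[Proposition 8.7.1]{kollar-adj}, there are effective $\QQ$-divisors $D'$, with class arbitrarily close to that of $D$, with the following property. Near the generic point of $V$, the pair $(X,D')$ is log canonical and has a unique log canonical place $E$, whose centre is $V$. The jump $(D',E)$ has $J\neq J'=\O_X$ at that generic point. Apply Lemma \ref{lem:jump}(c) and pass to the limit.
\end{proof}

\begin{lemma}\label{lem:local}
Let $V\subset X$ be an integral curve with a singular point of multiplicity $e$, embedding dimension $r$ and maximal ideal $\n$. Then $\gamma\geq e$. Moreover:
\begin{enumerate}[(a)]
\item if $r=2$ and $e\geq3$, then $\cc\subset\n^2$ and $\gamma\geq2e$;
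\item if $e\geq4$, then $\gamma\geq2e-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the local ring and $\widetilde R$ its normalization. Then $\widetilde R/\n^j\widetilde R$ has length $je$. Since $\cc\subset\n$, we get $\gamma\geq e$. Since $\cc\cong\widetilde R$, the minimal number of generators of the ideal $\cc\subset R$ is $e$.

Write $R$ as a quotient of a regular local ring of dimension $r\leq3$. Suppose that the image of $\cc$ in $\n/\n^2$ has dimension at least $r-1$. Then the preimage of $\cc$ contains $r-1$ members of a regular system of parameters, so it is generated by $r$ elements, and $e\leq r$.

Thus, if $e>r$, the image of $\cc$ in $\n/\n^2$ has dimension at most $r-2$. The same then holds for its image in $\widetilde R/\n^2\widetilde R$, so $\gamma\geq2e-r+2$. Both (a) and (b) follow.
\end{proof}

\subsection{Walls}

We call a jump $(D,E)$ a \emph{wall} of \emph{cost} $c$ if
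\begin{itemize}
\item $D\equiv cL$ with $c<5$;
\item $E$ is the only component of $\pi^*D$ with integral coefficient in $B$;
\item $J\subset I$ and $J'\not\subset I$.
\end{itemize}
Then $J'=\J((1-\theta)D)$ for $0<\theta\ll1$. By Nadel vanishing, the map
\begin{equation}\label{eq:lift}
H^0(X,J'\otimes N)\longrightarrow H^0(V,G\otimes N)
\end{equation}
is surjective.

\begin{lemma}\label{lem:H1}
Let $(D,E)$ be a wall. If a subsheaf $G'\subset(J'\cap I)/J$ has finite colength in $G$, then $H^1(G'\otimes N)\neq0$. In particular, the centre of a wall is not a point.
\end{lemma}

\begin{proof}
Otherwise $H^0(G\otimes N)$ surjects onto $(G/G')\otimes N$, and hence onto $(J'/(J'\cap I))\otimes N$. Now $J'/(J'\cap I)$ is a nonzero ideal of $\O_Z$. So it contains a nonzero element which vanishes at a point of $Z$. Lifting this element via (\ref{eq:lift}) contradicts (\ref{eq:Z}). For the last assertion, take $G'=0$.
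\end{proof}

A point of $Z$ is \emph{active} for a wall if $J'\not\subset I$ at that point. Active points exist and lie on $V$. Let $F$ be the part of the divisor of $I\O_Y$ which lies over the active points. By Lemma \ref{lem:H1}, $E$ is not a component of $F$. We put
$$
J'_u=\pi_*\O_Y(E-\fl{B+uF})\quad\text{and}\quad \delta=\min\{u\geq0\mid J'_u\subset I\}.
$$
The positive rational number $\delta$ is the \emph{deficit} of the wall.

\begin{lemma}\label{lem:degree}
Consider a wall whose centre is a curve. Let $A$ be the part of the divisor of $I\O_\tV$ which lies over the active points. Then
$$
\delta\leq1\quad\text{and}\quad (5-c)\ell\leq\delta\deg A.
$$
\end{lemma}

\begin{proof}
We have $F|_E=f^*A$. By local vanishing, the image of $J'_u$ in $G$ is
$$
G_u=f_*\O_E(E-\fl{B+uF}),
$$
which has finite colength. At the active points $G_1=G(-A)=IG$. Hence $J'_1\subset I$, and $\delta\leq1$.

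By Lemma \ref{lem:H1}, $H^1(G_\delta\otimes N)\neq0$. As in (\ref{eq:adj}),
$$
(E-\fl{B+\delta F})|_E\sim_\QQ K_E+\{B+\delta F\}|_E-f^*\big(\nu^*(K_X+D)+\delta A\big).
$$
Koll\'ar vanishing thus forces $(N-K_X-D)\cdot V\leq\delta\deg A$.
\end{proof}

\section{Reduction to curves}

In this section we construct a wall whose centre is a curve, while controlling its cost and deficit.

\subsection{Construction of walls}

\begin{lemma}\label{lem:construct}
Let $D_0\equiv c_0L$ and $\Theta\equiv L$ be effective $\QQ$-divisors, and let $T,\sigma>0$ be rational with $c_0+T<5$. Suppose that $\J(D_0)\not\subset I$ and that
$$
\J(D_0+t\Theta;I^{(T-t)/\sigma})\subset I\quad\text{for all rational } t\in[0,T].
$$
Then for every $\eps>0$ there is a wall with
$$
\delta\leq T/\sigma\quad\text{and}\quad c+\sigma\delta\leq c_0+T+\eps,
$$
whose centre lies in the support of $\J(D_0)/\J(D_0+T\Theta)$.
\end{lemma}

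\begin{proof}
Let $\pi:Y\to X$ be a log resolution of $D_0+\Theta$ and $I$. Let $F_1,\dots,F_r$ be the exceptional divisors together with the components of $\pi^*(D_0+\Theta)$. The vectors $(a_i)\in(0,1)^r$ for which $\pi^*L-\sum a_iF_i$ is ample form a nonempty open set. For a rational vector in this set, write
$$
\pi^*L\sim_\QQ\tfrac1qH+\sum a_iF_i,
$$
where $H$ is a general member of a very ample linear system. The right hand side is the pullback of an effective $\QQ$-divisor $\Theta'\sim_\QQ L$. Put
$$
D_t=D_0+t(\Theta+\eta\Theta')\quad\text{and}\quad B_t=\pi^*D_t-K_{Y/X}.
$$
Fix a rational $\eta>0$ such that $\eta T<\min\{1,\eps,5-c_0-T\}$ and $\J(D_T)=\J(D_0+T\Theta)$. This can be done independently of $(a_i)$.

The coefficient of $H$ in $B_t$ lies in $(0,1)$ for $t\in(0,T]$. The coefficient of each $F_i$ is strictly increasing in $t$. If $(a_i)$ avoids finitely many affine hyperplanes, no two of these coefficients are integers for the same $t\in(0,T]$.

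Let $t\in(0,T]$ be minimal with $\J(D_t)\subset I$. Then exactly one component $E$ of $\pi^*D_t$ has integral coefficient in $B_t$, and $(D_t,E)$ is a wall of cost $c=c_0+t(1+\eta)$. The claim on its centre follows from
$$
\J(D_0)\supset J'\supset J\supset\J(D_T).
$$
For rational $t'\in[0,t)$ and $u=(T-t')/\sigma$, we have $\fl{B_{t'}+uF}\leq\fl{B_t+uF}-E$. So $J'_u\subset\J(D_{t'};I^u)\subset I$ at the active points. Letting $t'\to t$ gives $\delta\leq(T-t)/\sigma$, which implies both inequalities.
\end{proof}

\subsection{The case when the centre is a surface}

\begin{lemma}\label{lem:surface}
Let $(D,E)$ be a wall of cost $c_1$ and deficit $\delta_1$ whose centre is a surface $S$. Let $\mu$ be the sum of the Samuel multiplicities of $I\O_S$ at the active points.
\begin{enumerate}[(a)]
\item We have $\mu\leq5$ if $Z$ is non-reduced and $\mu\leq4$ if $Z$ is reduced. Moreover $\delta_1\leq b$, where
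$$
b=\begin{cases}3-\mu/2&\text{if $Z$ is non-reduced,}\\ 2&\text{if $Z$ is reduced and }\mu\leq3,\\ 1&\text{if $Z$ is reduced and }\mu=4.\end{cases}
$$
\item Let $\sigma>\sqrt{\mu/(L^2S)}$ be rational with $c_1+\sigma\delta_1<5$. Then for every $\eps>0$ there is a wall whose centre is a curve in $S$, with $\delta\leq\delta_1+\eps$ and $c+\sigma\delta\leq c_1+\sigma\delta_1+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D\geq S$, we have $J'_u\subset\J((1-\theta)S;I^u)$ at the active points, for all $\theta\in(0,1)$.

If $Z$ is non-reduced, counting monomials shows that $\O_S/I^j\O_S$ has length $v(S)j^2/2+O(j)$. So $\mu=v(S)$, and (\ref{eq:v}) gives $0<\delta_1\leq3-\mu/2$.

Suppose that $Z$ is reduced, and let $y$ be an active point. Blowing up $y$ shows that $J'_u\subset I$ at $y$ whenever $u\geq0$ and $u>3-\operatorname{mult}_yS$. As $J'_u=J'$ for small $u$, we get $\operatorname{mult}_yS\in\{1,2\}$. This proves (a).

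For (b), put $k=\sigma j$ with $j$ large and divisible. Since $(L^2S)\sigma^2>\mu$, there is a nonzero section of $kL|_S$ which lies in $I^j\O_S$ at the active points. We may assume that $k\geq5$, and that $I_S(kL)$ is globally generated with vanishing $H^1$. Let $s\in H^0(X,kL)$ be a general lift of our section. Put
$$
\Theta=\tfrac1k\operatorname{div}(s),\qquad T=\sigma(\delta_1+2\eta),\qquad D_0=(1-\theta)D,
$$
where $\eta>0$ is a small rational number with $c_1+T<5$. Recall that $E$ is the only component of $\pi^*D$ with integral coefficient in $B$. So for sufficiently small rational $\theta>0$ we have $\J(D_0)=J'$ and
\begin{align}
\fl{B-\theta\pi^*D+(\eta/j)\pi^*S}&\geq\fl B,\label{eq:a}\\
\fl{B-\theta\pi^*D+(\delta_1+\eta)F}&\geq\fl{B+\delta_1F}-E.\label{eq:b}
\end{align}

We check the hypothesis of Lemma \ref{lem:construct}. At an inactive point it holds because $\J(D_0)\subset I$ there. At an active point $s\in I^j+I_S$, and the summation formula gives
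$$
\J(D_0+t\Theta;I^{(T-t)/\sigma})\subset\sum_{0\leq\beta\leq t/k}\J(D_0+\beta S;I^{\delta_1+2\eta-j\beta}).
$$
The terms with $j\beta\geq\eta$ lie in $J\subset I$ by (\ref{eq:a}). The other terms lie in $J'_{\delta_1}\subset I$ by (\ref{eq:b}).

For small $\eta$, Lemma \ref{lem:construct} thus gives a wall with the required inequalities. Its centre lies in the support of $\J(D_0)/\J(D_0+T\Theta)$. This sheaf vanishes outside $\operatorname{div}(s)$. It also vanishes outside $S$ by Bertini's theorem, because $s$ is general and $T/k<1$. So the centre lies in $S\cap\operatorname{div}(s)$, and it is a curve by Lemma \ref{lem:H1}.
\end{proof}

\subsection{Bounds on $c$ and $\delta$}

\begin{proposition}\label{prop:bounds}
In each of the following cases there is a wall whose centre is a curve $V$ and which has the stated property.
\begin{enumerate}[(a)]
\item If $Z$ is reduced: $c+2\delta<5$.
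\item If $Z$ is non-reduced: $c+\frac74\delta<4.53$. In addition, either $c+\sqrt2\,\delta<3.942$, or $V$ lies on an integral surface $S$ with $L^2S=1$.
\item If $Z$ is non-reduced and lies on an integral surface $S\equiv L$: $c+\sqrt2\,\delta<3.942$.
\item If $Z$ is non-reduced and $L^3\geq10$: $c+\frac32\delta<3.5$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from an effective $\QQ$-divisor $\Theta\equiv L$ and a rational $\tau\in(0,1.26]$ with
\begin{equation}\label{eq:tau}
\J(t\Theta;I^{3-t/\tau})\subset I\quad\text{for }0\leq t\leq3\tau.
\end{equation}
Such a $\Theta$ exists whenever $\tau^3L^3>2$. Indeed, $I^j$ has colength $2\binom{j+2}3$. So for $k=\tau j$ large and divisible there is a nonzero $s\in H^0(X,I^j(kL))$, and $\Theta=\frac1k\operatorname{div}(s)$ satisfies (\ref{eq:tau}) by Skoda's theorem. We take $\tau=1.26$ in (a) and (b), and $\tau=0.585$ in (d). In (c) we take $\Theta=S$ and $\tau=2/v(S)\leq1$, for which (\ref{eq:tau}) follows from (\ref{eq:v}).

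In what follows, $\eps$ denotes errors which can be made arbitrarily small. Apply Lemma \ref{lem:construct} with $D_0=0$, $\sigma=\tau$ and $T=3\tau$. It gives a wall with $c_1\leq\tau(3-\delta_1)+\eps$, whose centre lies in the support of $\Theta$.

Suppose that this centre is a surface $S$. Let $\mu$ and $b$ be as in Lemma \ref{lem:surface}, and put $\sigma_0=\sqrt{\mu/(L^2S)}$. Writing $a_+=\max\{a,0\}$, define
$$
\varphi(u)=\tau(3-u)+(\sigma_0-\tau)_+\,(b-u)_+.
$$
Then $c_1+\sigma_0\delta_1\leq\varphi(0)+\eps$, and we will see that $\varphi(0)<5$ in all cases. Lemma \ref{lem:surface}(b), with $\sigma$ close to $\sigma_0$, gives a wall centred on a curve in $S$ with $\delta\leq\delta_1+\eps$ and
$$
c\leq\tau(3-\delta)+(\sigma_0-\tau)(\delta_1-\delta)+\eps.
$$
Hence $c\leq\varphi(\delta)+\eps$. If the first centre is already a curve, we keep the first wall. The same bound then holds without the second term of $\varphi$.

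The function $\varphi$ is convex, and $0<\delta\leq1$ by Lemma \ref{lem:degree}. So for any $\rho>0$,
\begin{equation}\label{eq:convex}
c+\rho\delta\leq\max\{\varphi(0),\ \varphi(1)+\rho\}+\eps.
\end{equation}

In case (a) we have $\varphi(0)\leq1.26+2\sqrt3<4.73$ and $\varphi(1)\leq1.26+\sqrt3<3$. This proves (a).

For non-reduced $Z$, the following table lists upper bounds for $(\varphi(0),\varphi(1))$.
$$
\begin{array}{c|c|c|c}
\mu&\tau=1.26,\ L^2S\geq1&\tau=1.26,\ L^2S\geq2&\tau=0.585,\ L^2S\geq1\\ \hline
1&(3.78,\ 2.52)&(3.78,\ 2.52)&(2.80,\ 1.80)\\
2&(4.09,\ 2.68)&(3.78,\ 2.52)&(3.42,\ 1.9993)\\
3&(4.49,\ 2.76)&(3.78,\ 2.52)&(3.48,\ 1.75)\\
4&(4.52,\ 2.52)&(3.935,\ 2.52)&(3.17,\ 1.17)\\
5&(4.27,\ 2.52)&(3.941,\ 2.52)&(2.59,\ 1.17)
\end{array}
$$
The first row also covers the case where no surface occurs. Items (b) and (d) now follow from (\ref{eq:convex}).

In case (c), the only surface which can occur is the given one. Then $2\leq\mu\leq5$ and $\tau=2/\mu$. Hence
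$$
\varphi(0)\leq1+\sqrt\mu\,(3-\mu/2)\leq1+2\sqrt2\quad\text{and}\quad\varphi(1)\leq1+\sqrt2.
$$
If no surface occurs, then $\varphi(0)\leq3$ and $\varphi(1)\leq2$. As $1+2\sqrt2<3.942$, this proves (c).
\end{proof}

\section{Walls centred on curves}

\subsection{$Z$ is reduced}

\begin{proposition}\label{prop:points}
The line bundle $N$ separates any two distinct points of $X$.
\end{proposition}

\begin{proof}
Otherwise we may take $Z$ to be reduced. Consider the wall from Proposition \ref{prop:bounds}(a). At an active point $J'=\O_X$, so $V$ is smooth there by Lemma \ref{lem:jump}(a). Hence $\deg A\leq2$. Lemma \ref{lem:degree} then gives $5-c\leq2\delta$, a contradiction.
\end{proof}

\subsection{$Z$ is non-reduced}

From now on $Z$ is supported at a single point $x$. For a wall centred on a curve $V$, we write
$$
\n=\m\O_V,\qquad \n\O_\tV=\O_\tV(-P),\qquad e=\deg P=\operatorname{mult}_xV.
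$$
Since $\m^2\subset I\subset\m$, we have $P\leq A\leq2P$.

\begin{proposition}\label{prop:curve}
Consider a wall centred on a curve $V$, with $c+2\delta<5$. Then $V$ is singular at $x$ and
\begin{equation}\label{eq:genus}
2g-2+\gamma\leq K_X\cdot V+c\ell.
\end{equation}
Moreover, one of the following holds:
\begin{enumerate}[(i)]
\item $(5-c)\ell\leq\delta e$;
\item $(5-c)\ell\leq\min\{1,\ \delta(e+1)\}$ and $\cc\not\subset\n^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem:degree} gives $2<\deg A\leq2e$, so $V$ is singular at $x$. By Lemma \ref{lem:jump}(a), $J'$ is not principal at $x$.

Suppose that a component $S$ of $D$ through $x$ has coefficient at least one. Then $J'=I_S\cdot\mathfrak b$ for some ideal $\mathfrak b$. Since $J'\not\subset\m^2$, this ideal is trivial at $x$, and so $J'$ is principal there. Hence no such component exists.

As $J$ is nontrivial along $V$, the log canonical threshold $t$ of $D$ at the generic point of $V$ is at most one. By the previous paragraph, $V$ is a log canonical centre of $(X,tD)$. Lemma \ref{lem:subadj} now gives (\ref{eq:genus}).

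If $A=P$, then (i) is Lemma \ref{lem:degree}. So assume that $A\neq P$. Then $I\O_V\neq\n$. Since $\m/I$ has length one, this implies $I_V\subset I$. In particular $J'\not\subset I_V$, and Lemma \ref{lem:jump}(c) shows that
$$
G\subset\cc\subset\n\quad\text{and}\quad G\not\subset I\O_V.
$$
Thus $\cc\not\subset\n^2$.

Let $q\in\tV$ be any point at which the coefficients of $A$ and $P$ satisfy $A_q>P_q$. As $I\O_V$ has colength one in $\n$, we have at $x$
$$
I\O_V=\{h\in\n\mid\operatorname{ord}_qh>P_q\}.
$$
Hence $G$ has order exactly $P_q$ at $q$. Fix one such point $p$. The same description shows that $G(-p)\subset I\O_V$.

This inclusion has two consequences. First, Lemmas \ref{lem:H1} and \ref{lem:jump}(b) give $N\cdot V-1\leq(K_X+D)\cdot V$, so $(5-c)\ell\leq1$. Second, $A_q$ is at most the order of $G(-p)$ at $q$, for every $q$ as above. So $A=P+p$, and (ii) follows from Lemma \ref{lem:degree}.
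\end{proof}

\section{Threefolds with $K_X\equiv0$}\label{sec:CY}

In this section $K_X\equiv0$ and $Z$ is non-reduced.

\subsection{$c+\frac74\delta<4.53$}

\begin{lemma}\label{lem:triple}
Consider a wall centred on a curve $V$, with $c+\frac74\delta<4.53$. Then $\ell=1$, $e=3$, and $V$ has embedding dimension three at $x$. In particular, $Z\subset V$.
\end{lemma}

\begin{proof}
Since $\delta\leq1$, we have $c+2\delta<5$. So Proposition \ref{prop:curve} applies, and $\gamma\leq c\ell+2$.

Suppose first that $e\geq4$. Lemma \ref{lem:local}(b) gives
\begin{equation}\label{eq:e4}
2e-c\ell\leq3,
\end{equation}
and so $\ell\geq2$. In case (i) of Proposition \ref{prop:curve},
$$
\frac{2e-c\ell}{\ell}\ \geq\ \frac{2(5-c)}{\delta}-c\ >\ \frac{0.94}{\delta}+1.75\,\delta-1.03\ \geq\ 2\sqrt{1.645}-1.03\ >\ \frac32.
$$
This contradicts (\ref{eq:e4}). In case (ii), $\ell\geq2$ forces $c\geq4.5$, so $\delta<0.02$. Then $e+1\geq(5-c)\ell/\delta>23\ell$, which again contradicts (\ref{eq:e4}). Hence $e\leq3$.

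In case (i), $c+2\delta<5$ gives $e>2\ell$. So $e=3$, $\ell=1$ and $c+3\delta\geq5$. Together with the hypothesis, this yields $\delta>0.376$ and $c<4$. Thus $\gamma<6$, and $V$ is not planar at $x$ by Lemma \ref{lem:local}(a).

In case (ii) we have $c\geq4$. Hence $\delta<0.31$ and $c+3\delta<5$. So $e+1>3\ell$, and again $e=3$ and $\ell=1$. Since $\cc\not\subset\n^2$, Lemma \ref{lem:local}(a) shows that $V$ is not planar at $x$.

In both cases $I_V\subset\m^2\subset I$.
\end{proof}

\subsection{$c+\sqrt2\,\delta<3.942$}

\begin{lemma}\label{lem:cheap}
No wall centred on a curve satisfies $c+\sqrt2\,\delta<3.942$.
\end{lemma}

\begin{proof}
Consider such a wall. Since $\delta\leq1$, Lemma \ref{lem:triple} applies to it. As $c<4$, we are in case (i) of Proposition \ref{prop:curve}, so $c+3\delta\geq5$. If $c\geq3$, this would give $c+\sqrt2\,\delta\geq3+\frac23\sqrt2>3.942$. Hence $c<3$.

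Since $I_V\subset I$, Lemma \ref{lem:jump}(c) identifies $G$ with an ideal of $\O_\tV$ contained in $\n$. So $n:=-\deg G\geq3$. We have $G(-P)=\n G\subset I\O_V$, and hence $H^1(G(-P)\otimes N)\neq0$ by Lemma \ref{lem:H1}. Combining this with Lemma \ref{lem:jump}(c), we find
$$
2\ \leq\ N\cdot V-3\ \leq\ 2g-2+n\ \leq\ c\ <\ 3.
$$
Therefore $\tV\cong\PP^1$, $N\cdot V=5$ and $n=4$. Write $G=\O_\tV(-P-y)$ with $y\in\tV$.

At $x$ we have $\O_\tV(-P-y)\subset\n\subset\O_\tV(-P)$, and $\n$ generates the right hand side over $\O_\tV$. So $\n=\O_\tV(-P)$ and $\n^2=\O_\tV(-2P)$ at $x$. Note that $\nu^*N(-2P)\cong\O_{\PP^1}(-1)$ has no cohomology.

If $\nu(y)=x$, then $G'=\O_\tV(-2P)$ is a subsheaf of $G\cap I\O_V$ with $H^1(G'\otimes N)=0$. This contradicts Lemma \ref{lem:H1}.

So $\nu(y)\neq x$. The map
$$
H^0(\tV,\nu^*N(-P))\longrightarrow(\n/\n^2)\otimes N
$$
is an isomorphism of three-dimensional vector spaces. Let $U$ be the image of $H^0(X,\m\otimes N)$ in the left hand side. By (\ref{eq:Z}), $U$ maps into $(I\O_V/\n^2)\otimes N$, so $\dim U\leq2$. By (\ref{eq:lift}), $U$ contains the two-dimensional space $H^0(\tV,\nu^*N(-P-y))$. Thus every section of $N$ which vanishes at $x$ also vanishes at $\nu(y)$. This contradicts Proposition \ref{prop:points}.
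\end{proof}

\subsection{$L^2S=1$}

\begin{lemma}\label{lem:degreeone}
Let $V\subset X$ be an integral curve with $L\cdot V=1$ which has a point of multiplicity three and embedding dimension three. If $V$ lies on an integral surface $S$ with $L^2S=1$, then $S\equiv L$.
\end{lemma}

\begin{proof}
The surface $S$ is Gorenstein, with $K_S\equiv S|_S$. By Lemma \ref{lem:local}, $2g-2+\gamma\geq1$. We first show that
\begin{equation}\label{eq:SV}
K_S\cdot V\geq0.
\end{equation}

If $S$ is singular along $V$, let $t\in(0,1]$ be its log canonical threshold at the generic point of $V$. Then $V$ is a log canonical centre of $(X,tS)$, and Lemma \ref{lem:subadj} gives $tS\cdot V\geq1$.

Otherwise, choose a resolution $\rho:S'\to S$ on which the strict transform $\tV$ of $V$ and the exceptional curves form an snc divisor. Let $\Gamma\geq0$ be the exceptional $\QQ$-divisor such that $V^*=\tV+\Gamma$ has degree zero on all exceptional curves. Put $Q=\omega_{S'}(-\fl\Gamma)|_\tV$. By local vanishing, $R^1\rho_*\omega_{S'}(-\tV-\fl\Gamma)=0$. So $\rho_*\omega_{S'}(-\fl\Gamma)\to Q$ is surjective.

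The kernel of this surjection vanishes at the generic point of $V$ after restriction to $V$. Under the trace map $\rho_*\omega_{S'}\to\omega_S$, it therefore maps to zero in the line bundle $\omega_S|_V$. We obtain an injection $Q\to\omega_S|_V$. Thus $Q\otimes\omega_S^{-1}$ is an ideal of $\O_\tV$ contained in $\cc$, and
$$
K_S\cdot V-\gamma\ \geq\ \deg Q\ =\ 2g-2-(\tV+\fl\Gamma)\cdot\tV\ \geq\ 2g-2-(V^*)^2.
$$
The Hodge index theorem gives $(V^*)^2\leq(L\cdot V)^2/(L^2S)=1$. This proves (\ref{eq:SV}).

Suppose now that $S\not\equiv L$. By the Hodge index theorem on $X$, we have $(LS^2)(L^3)\leq(L^2S)^2=1$, and equality would force $S\equiv L$. So $K_S\cdot L=LS^2\leq0$. This number is odd, because
$$
\chi(\O_S(L))-\chi(\O_S)=\tfrac12(1-K_S\cdot L).
$$
Hence $K_S\cdot L\leq-1$.

Let $\tS$ be the minimal resolution of the normalization of $S$, and let $H$ be the pullback of $L$. Then $H^2=1$ and
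\begin{equation}\label{eq:KH}
K_\tS\cdot H\leq K_S\cdot L\leq-1.
\end{equation}
If the first inequality is an equality, then the conductor divisor of $S$ vanishes, so $S$ is normal.

Assume that $K_\tS+H$ is nef. Then both inequalities in (\ref{eq:KH}) are equalities, and $K_\tS\equiv-H$ by the Hodge index theorem. So $S$ is normal with $K_S\equiv-L|_S$, contrary to (\ref{eq:SV}).

Hence $K_\tS+H$ is negative on a $K_\tS$-negative extremal ray. Every $(-1)$-curve on $\tS$ has positive $H$-degree, so it does not span this ray. Thus $\tS$ is either $\PP^2$, or a $\PP^1$-bundle over a curve $C$ whose fibres have $H$-degree one.

If $\tS=\PP^2$, or if $\tS\to S$ contracts a curve, then all divisor classes pulled back from $S$ are numerically proportional to $H$. So $K_S$ is numerically a negative multiple of $L|_S$, again contrary to (\ref{eq:SV}).

In the remaining case $H$ is ample, and $\tS$ is the projectivization of an ample vector bundle of rank two and degree one on $C$. No such bundle exists on $\PP^1$. Hence $(K_\tS+H)\cdot H=2g(C)-2\geq0$. By (\ref{eq:KH}), $S$ is normal, so $S=\tS$ is smooth. This is impossible, since $V$ has a point of embedding dimension three.
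\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $N$ is not very ample, and let $Z$ be as in Section \ref{subsec:notation}. By Proposition \ref{prop:points}, $Z$ is non-reduced.

Assume first that $K_X\equiv0$, and take the wall from Proposition \ref{prop:bounds}(b). By Lemma \ref{lem:triple}, its centre $V$ contains $Z$, has degree one, and has a non-planar triple point. By Lemma \ref{lem:cheap}, the second alternative of Proposition \ref{prop:bounds}(b) holds. That is, $V$ lies on an integral surface $S$ with $L^2S=1$. Lemma \ref{lem:degreeone} shows that $S\equiv L$. Since $Z\subset S$, Proposition \ref{prop:bounds}(c) provides another wall centred on a curve, this time with $c+\sqrt2\,\delta<3.942$. This contradicts Lemma \ref{lem:cheap}.

Assume next that $2L-K_X$ is nef and $L^3\geq10$, and take the wall from Proposition \ref{prop:bounds}(d). It satisfies $c<3.5$ and $c+3\delta<5$. So case (i) of Proposition \ref{prop:curve} holds, and $e\geq3\ell+1\geq4$. Lemma \ref{lem:local}(b) and (\ref{eq:genus}) give
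$$
2e-3\leq(2+c)\ell.
$$
The left hand side is at least $6\ell-1\geq5\ell$, so $c\geq3$. Then $\delta<\frac13$, and $e\geq(5-c)\ell/\delta>\frac92\ell$. Thus $2e-3>6\ell>(2+c)\ell$, a contradiction.
\end{proof}

\section{The weighted hypersurface of degree ten}\label{sec:example}

A well-known example shows that Theorem \ref{thm:main}(a) cannot be improved. Let
$$
X=\{w^2=f(x_0,x_1,x_2,y)\}\subset\PP(1,1,1,2,5),
$$
where $f$ is general of weighted degree ten. Then $X$ avoids the two singular points of the ambient space. It is a smooth Calabi--Yau threefold, and $L=\O_X(1)$ is an ample line bundle with $L^3=1$. The sections of $4L$ do not involve $w$. They are therefore invariant under the involution $w\mapsto-w$, and $4L$ is not very ample.

Our argument does not settle Fujita's conjecture for all threefolds. Propositions \ref{prop:bounds} and \ref{prop:curve} hold without any assumption on $K_X$, but the inequality (\ref{eq:genus}) no longer excludes the curve $V$ when $K_X\cdot V$ is large compared to $L\cdot V$.

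\begin{thebibliography}{99}

\bibitem{BBMT} A. Bayer, A. Bertram, E. Macr\`i and Y. Toda, \emph{Bridgeland stability conditions on threefolds II: An application to Fujita's conjecture}, J. Algebraic Geom. 23 (2014), 693--710.

\bibitem{ein} L. Ein, \emph{Multiplier ideals, vanishing theorems and applications}, in: Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. 62, Part 1 (1997), 203--219.

\bibitem{EL} L. Ein and R. Lazarsfeld, \emph{Global generation of pluricanonical and adjoint linear series on smooth projective threefolds}, J. Amer. Math. Soc. 6 (1993), 875--903.

\bibitem{fujita} T. Fujita, \emph{Towards a separation theorem of points by adjoint linear systems on polarized threefolds}, arXiv:alg-geom/9411001.

\bibitem{GP} F. J. Gallego and B. P. Purnaprajna, \emph{Very ampleness and higher syzygies for Calabi--Yau threefolds}, Math. Ann. 312 (1998), 133--149.

\bibitem{han} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

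\bibitem{helmke} S. Helmke, \emph{On Fujita's conjecture}, Duke Math. J. 88 (1997), 201--216.

\bibitem{JM} S.-Y. Jow and E. Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008), 359--373.

\bibitem{kawamata} Y. Kawamata, \emph{On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. 308 (1997), 491--505.

\bibitem{subadj} Y. Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. 120 (1998), 893--899.

\bibitem{KMM} Y. Kawamata, K. Matsuda and K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987), 283--360.

\bibitem{kollar} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem{kollar-adj} J. Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford University Press, 2007, 134--162.

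\bibitem{laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{MS} C. Martinez and B. Schmidt, \emph{Bridgeland stability on blow ups and counterexamples}, Math. Z. 292 (2019), 1495--1510.

\bibitem{masek} V. Ma\c{s}ek, \emph{Very ampleness of adjoint linear systems on smooth surfaces with boundary}, Nagoya Math. J. 153 (1999), 1--29.

\bibitem{OP} K. Oguiso and T. Peternell, \emph{On polarized canonical Calabi--Yau threefolds}, Math. Ann. 301 (1995), 237--248.

\bibitem{openai} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{reider} I. Reider, \emph{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. 127 (1988), 309--316.

\bibitem{takagi} S. Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006), 1345--1362.

\end{thebibliography}

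\end{document}
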